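\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Fp}{\overline{\mathbb{F}}_p}
\newcommand{\hc}{\hat h_{\mathrm{crit}}}
\newcommand{\OO}{\mathcal{O}}

\begin{document}

\title{The Fibers of the McMullen Map in Any Dimension and Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that if two separable endomorphisms of $\PP^N$ of the same degree, over a number field or a function field of any characteristic, have many multipliers in common, and one of them has positive critical height, then they are related by a periodic algebraic correspondence. The multipliers are unmarked, and an exponentially small proportion of them suffices. In positive characteristic, tame or wild, it follows that two isospectral separable rational functions that are not postcritically finite are factors of a single rational function. When the characteristic exceeds the degree, this conclusion holds in all but finitely many fibers of the McMullen map. The proof compares the primes at which two cycles with equal multipliers meet the critical loci.
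\end{abstract}

\section{Introduction}

Let $f$ be an endomorphism of $\PP^N$ of degree $d\geq2$, and write $f^n$ for its $n$th iterate. At a fixed point of $f^n$, the differential of $f^n$ acts on the tangent space, and we call its determinant the \textbf{multiplier}. For $N=1$ this is the usual derivative. The multipliers at all the fixed points of $f^n$, listed with multiplicity and in no particular order, form the \textbf{period-$n$ spectrum} of $f$. The spectra define the McMullen map on the moduli space of endomorphisms. Two maps are \textbf{isospectral} if they lie in the same fiber, that is, if their spectra agree for every $n$.

For $N=1$ and characteristic $p>d$, Levy~\cite{Lev} showed that only finitely many fibers have positive dimension. This leaves open what two maps in one fiber have to do with each other. Recall that a rational function is \textbf{postcritically finite}, or PCF, if each of its critical points has a finite orbit. Our first result holds for all $p$ and $d$:

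\begin{thm}\label{charp}
Let $k$ be an algebraically closed field of characteristic $p>0$, and let $f,g\in k(z)$ have degree $d\geq2$, with $f$ separable and not PCF. Suppose their period-$n$ spectra agree for infinitely many primes $n$. Then there are separable nonconstant $h,\pi_1,\pi_2\in k(z)$ such that
$$f\circ\pi_1=\pi_1\circ h,\qquad g\circ\pi_2=\pi_2\circ h.$$
\end{thm}

One cannot ask for $f$ and $g$ to be conjugate, because $U\circ V$ and $V\circ U$ are always isospectral. Passing from one to the other is called an \textbf{elementary transformation}. The appropriate relations, in any dimension, are the following.

\begin{defn}
Two endomorphisms $f,g$ of $\PP^N$ are \textbf{linked} if, over the algebraic closure, there is an irreducible closed subvariety $W\subsetneq\PP^N\times\PP^N$ that surjects onto both factors and satisfies $(f\times g)(W)=W$. They are \textbf{intertwined} if we can take $\dim W=N$.
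\end{defn}

The two notions coincide for $N=1$. Some hypothesis on $f$ is needed in Theorem~\ref{charp}: the Latt\`es maps induced by duplication on two non-isogenous elliptic curves in odd characteristic are isospectral but not intertwined.

Over $\mathbb C$, McMullen~\cite{McM} proved that the fibers for $N=1$ are finite away from the flexible Latt\`es maps. Ji and Xie~\cite{JX} proved that a general fiber is a single point. They did so by showing that certain isospectral one-parameter families are intertwined, and they announced the same for all non-isolated components of the non-injective locus. Zhang~\cite{Zha} proved that periods one and two determine a general rational function in every characteristic other than $2$. For $N\geq2$, the results we know of concern a general complex map~\cite{GTV,GT}, and Ji and Xie raise the problem of extending the theory to this case. We will treat individual maps in every dimension. The condition that $f$ not be PCF is replaced by the positivity of a height.

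From now on, $K$ is a number field, or the function field of a curve over an algebraically closed field of any characteristic. Its places $v$ carry the weights $n_v$ of the product formula.

\begin{defn}\label{critdef}
Let $f$ be separable and defined over $K$, with homogeneous lift $F$. Let $\Omega=\sum_i(-1)^iX_i\,dX_0\wedge\dots\wedge\widehat{dX_i}\wedge\dots\wedge dX_N$. Then $F^*\Omega=A\Omega$, where $A$ is a nonzero form of degree $a=(N+1)(d-1)$ defining the critical divisor. Let $\Gamma_v(X)=\lim d^{-n}\log\|F^n(X)\|_v$, and let $\mu_v$ be the canonical probability measure of $f$ on the complex or Berkovich projective space at $v$. The \textbf{critical height} is
$$\hc(f)=\sum_v n_v\int\bigl(\log|A|_v-a\Gamma_v\bigr)\,d\mu_v .$$
\end{defn}

\begin{rem}
This is the canonical height of the critical divisor~\cite{CLT}. For $N=1$ it is the sum of the canonical heights $\hat h_f(c)$ of the critical points, with multiplicity. Over $\overline{\mathbb Q}$ it is comparable to an ample height on a dense Zariski open subset of moduli space~\cite[Theorem A]{GTV}, so it is positive there outside a set of bounded height.
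\end{rem}

\begin{thm}\label{higher}
Let $f,g$ be isospectral endomorphisms of $\PP^N$ of degree $d\geq2$ over $K$, where $K$ has characteristic $0$. If $\hc(f)>0$, then $f$ and $g$ are linked. If moreover the $f$-periodic subvarieties of dimension strictly between $0$ and $N$ are not Zariski dense, then $f$ and $g$ are intertwined.

The same holds in positive characteristic, provided $f$ and $g$ are separable and each of $f^n$ and $g^n$ has $(1-o(1))d^{Nn}$ simple fixed points along some infinite set of primes $n$.
\end{thm}

The next example shows how links of dimension greater than $N$ arise.

\begin{ex}
Let $\varphi,\psi$ be complex rational functions of degree $d$, with lifts $\Phi,\Psi$, and consider the endomorphism $[X:Y]\mapsto[\Phi(X):\Psi(Y)]$ of $\PP^3$. Its period-$n$ multipliers are $0$ on the lines $X=0$ and $Y=0$. Elsewhere they are $d^n\lambda\lambda'$, each taken $d^n-1$ times, where $\lambda$ and $\lambda'$ run over the spectra of $\varphi$ and $\psi$. Fixing $\varphi$ and moving $\psi$ in a flexible Latt\`es family gives an isospectral family. Any two of its members are linked by the hypersurface $[X]=[X']$.
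\end{ex}

Both theorems follow from a result that needs far less than equality of spectra. Say that $f$ and $g$ \textbf{share $m$ multipliers of period $n$} if there are distinct cycles $\OO_1,\dots,\OO_m$ of $f$ and distinct cycles $\OO'_1,\dots,\OO'_m$ of $g$, all of exact period $n$, such that $\OO_i$ and $\OO_i'$ have the same multiplier. We call $(\OO_i,\OO_i')$ a \textbf{matched pair}.

\begin{thm}\label{main}
Let $f,g$ be separable endomorphisms of $\PP^N$ of degree $d\geq2$ over $K$, with $\hc(f)>0$. Fix
$$\theta>\theta_0:=N-\frac1{N+1}.$$
Suppose that $f$ and $g$ share at least $d^{\theta n}$ multipliers of period $n$ for every $n$ in an infinite set $\mathcal N$. Then, for some $r$ dividing infinitely many elements of $\mathcal N$, the maps $f^r$ and $g^r$ are linked by a variety $W$. The points $(x,y)\in W$ whose cycles form a matched pair are Zariski dense in $W$.
\end{thm}

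We deduce Theorem~\ref{higher} right away.

\begin{proof}[Proof of Theorem~\ref{higher}]
The period-$n$ spectrum has $1+d^n+\dots+d^{Nn}$ entries. In characteristic $0$, all but $o(d^{Nn})$ of them come from simple fixed points, by the equidistribution of repelling points over $\mathbb C$~\cite{BD}. In positive characteristic we have assumed this. So $f$ and $g$ share $(1-o(1))d^{Nn}/n$ multipliers of period $n$ for infinitely many primes $n$, and Theorem~\ref{main} applies with $r=1$.

Suppose $\dim W=N+e$ with $0<e<N$. Take a periodic point $(x,y)\in W$ for which the fiber $W_y$ has pure dimension $e$. An iterate of $f$ fixes $x$ and maps $W_y$ into itself. Being finite, it maps components through $x$ onto components through $x$, so one of them is periodic. The points $x$ obtained in this way are dense in $\PP^N$. Hence the periodic subvarieties of dimension $e$ are dense.
\end{proof}

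The idea behind Theorem~\ref{main} is that a good prime divides a multiplier exactly when the cycle meets the critical divisor modulo that prime. Ji, Xie and Zhang~\cite{JXZ} used such primes to produce multiplicatively independent multipliers. If two cycles have the same multiplier, they meet their critical divisors at the same primes. Thus a point $x$ of the first cycle and the points $y$ of the second have, in total, a large greatest common divisor with respect to these divisors, in the sense of~\cite{BCZ,Sil}. The difficulty is that this total is spread over $n$ points $y$, and an unmarked spectrum does not say how to align the cycles. We show that it must concentrate, so that some $(x,y)$ lies on a hypersurface independent of $n$. A recurrence argument then finds $W$ inside that hypersurface.

The method needs primes, and gives nothing when $\hc(f)=0$. In particular it does not treat individual maps over $\Fp$. It also does not bound the degree of $W$.

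Section~\ref{proof} proves Theorem~\ref{main}. In Section~\ref{line} we prove Theorem~\ref{charp} and two consequences. The first says that for $p>d$ only finitely many fibers are left out.

\begin{cor}\label{finite}
Let $p>d\geq 2$. Apart from finitely many fibers of the McMullen map, all defined over $\Fp$, any two isospectral rational functions of degree $d$ in characteristic $p$ are intertwined.
\end{cor}

The second says how to get from one map in a fiber to another. Call $f$ a \textbf{quotient} of $u$ by a finite group $H\subset\operatorname{PGL}_2(k)$, possibly trivial, if $f\circ\pi=\pi\circ u$ for the map $\pi:\PP^1\to\PP^1/H\cong\PP^1$.

\begin{cor}\label{chain}
In the situation of Theorem~\ref{charp}, there are rational functions $u_1,u_2,h_1,h_2$ such that $f$ and $h_1$ are quotients of $u_1$, the maps $g$ and $h_2$ are quotients of $u_2$, and a finite chain of elementary transformations joins $h_1$ to $h_2$.
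\end{cor}

\section{Proof}\label{proof}

Let $F,G$ be lifts of $f,g$, and let $A,B$ be the corresponding critical forms of Definition~\ref{critdef}. Choose coordinates so that $X_0^a$ occurs in $A$ and $Y_0^a$ occurs in $B$. Fix a finite set $S$ of places, containing the archimedean ones, outside which $F,G,A,B$ are integral and these two coefficients and the resultants of $F$ and $G$ are units.

We write $\int\cdots dw$ for the normalized weighted sum over the places $w$ of any finite extension of $K$ over which the integrand is defined. Thus the places above $v$ have total measure $n_v$, the product formula reads $\int\log|z|_w\,dw=0$, and a nonzero vector $\xi$ has height $h(\xi)=\int\log\|\xi\|_w\,dw$, where $\|\cdot\|_w$ is the maximum norm. Let $1_S$ be the indicator of the places above $S$, and let $t^+=\max(t,0)$. The letter $C$ denotes a positive constant depending only on $F,G,K,S$, and $c_w$ denotes a function of the form $C\cdot1_S(w)$. Both may grow from one occurrence to the next.

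Every periodic point $x$ of $f$ has a lift $X$ that is periodic under $F$, unique up to a root of unity. We always evaluate forms at this lift, and likewise for $g$. Since $\bigl|\log\|F(X)\|_w-d\log\|X\|_w\bigr|\leq c_w$, periodic lifts satisfy $\bigl|\log\|X\|_w\bigr|\leq c_w$ and $\Gamma_w(X)=0$. If $F^n(X)=X$, then $\Omega$ at $X$ is a volume form on the tangent space at $x$. The chain rule therefore gives
\begin{equation}\label{mult}
\det D_xf^n=\prod_{i=0}^{n-1}A(F^iX).
\end{equation}
For periodic points $x$ of $f$ and $y$ of $g$, put
$$\alpha_w(x)=(-\log|A(x)|_w)^+,\qquad\beta_w(y)=(-\log|B(y)|_w)^+.$$
We use this notation only when $A(x)$ and $B(y)$ are nonzero.

Recall Siegel's lemma. For number fields see~\cite[\S2.9]{BG}; for function fields it is a dimension count using Riemann--Roch.

\begin{lem}\label{siegel}
A system of $R\leq M/2$ homogeneous linear equations over $K$ in $M\geq2$ unknowns, each of height at most $H$, has a nonzero solution $\xi\in K^M$ with $h(\xi)\leq C(RH/M+\log M)$.
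\end{lem}

We apply it in a basis adapted to the dynamics. Bases of this kind are due to Baker~\cite{Bak1} for $N=1$ and to Looper~\cite{Loo} in general.

\begin{lem}\label{basis}
For $D\geq2$, the forms of degree $D$ over $K$ have a basis $(b_i)$ with the following properties.
\begin{enumerate}
\item The coefficients of $b_i$ have $w$-adic absolute value at most $e^{c_wD}$.
\item If $X$ is periodic under $F$ and $\|X'-X\|_w\leq D^{-c_w}$, then $|b_i(X')|_w\leq D^{c_w}$.
\end{enumerate}
\end{lem}

\begin{proof}
As a graded module over $K[F_0,\dots,F_N]$, the ring $K[X]$ is generated by a finite set of monomials containing $1$. By induction on $D$, the forms of degree $D$ are spanned by products $u_0(X)u_1(FX)u_2(F^2X)\cdots$, where the $u_j$ belong to this set and $\sum d^j\deg u_j=D$. Choose a basis among these products. The first property holds because the coefficient norm of $F^j$ (the $\ell^1$ norm, if $w$ is archimedean) is at most $e^{c_wd^j}$.

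The second is clear away from $S$. Above $S$, only indices $j\leq\log_dD$ contribute nontrivial factors. The orbit of $X$ stays in a fixed ball, and $F$ is Lipschitz on bounded sets. So for a large enough $c_w$, each $F^jX'$ with $j\leq\log_dD$ lies within distance $1$ of $F^jX$. Then $b_i(X')$ is a product of at most $1+\log_dD$ bounded factors.
\end{proof}

Given an integer $\ell\geq2$, we take
$$D=2aN\ell^2,\qquad M=\binom{D+N}{N},$$
and let $(b_i)$ and $(b'_j)$ be the bases for $F$ and $G$. Note that $\log D$ and $\log M$ are at most $C\log\ell$. We can divide by $A^\ell$ with remainder as a polynomial in $X_0$. Hence the multiples of $A^\ell$ have codimension $R$ among forms of degree $D$, where $R$ is the number of monomials whose exponent of $X_0$ is less than $a\ell$. We have
\begin{equation}\label{codim}
R\leq a\ell\binom{D+N-1}{N-1}\leq\frac M{2\ell}.
\end{equation}

\begin{lem}\label{schwarz}
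Let $x,y$ be periodic under $f,g$. If $P=\sum\xi_{ij}b_i(X)b'_j(Y)$ lies in the ideal $(A(X)^\ell,B(Y)^\ell)$, then
$$\log|P(x,y)|_w\leq\log\|\xi\|_w+c_w\log\ell-\frac\ell a\Bigl(\min(\alpha_w(x),\beta_w(y))-c_w\log\ell\Bigr)^+.$$
Any $Q=\sum\xi_ib_i$ satisfies $\log|Q(x)|_w\leq\log\|\xi\|_w+c_w\log\ell$. If $A^\ell$ divides $Q$, we may subtract $\frac\ell a(\alpha_w(x)-c_w\log\ell)^+$ from the right side.
\end{lem}

\begin{proof}
Let $e_0=(1,0,\dots,0)$. The polynomial $A(X+te_0)$ has degree $a$ in $t$ and a fixed leading coefficient, so it has a root $t_1$ with $|t_1|_w\leq e^{c_w}|A(X)|_w^{1/a}$. Choose $t_2$ in the same way for $B$. Then
$$q(z)=P(X+zt_1e_0,\;Y+zt_2e_0)$$
vanishes to order at least $\ell$ at $z=1$. By Lemma~\ref{basis}, $|q|_w\leq\|\xi\|_w\ell^{c_w}$ on the disk about $0$ of radius $\rho=D^{-c_w}/\max(|t_1|_w,|t_2|_w)$. The Schwarz lemma, archimedean or not, gives $|q(0)|_w\leq\|\xi\|_w\ell^{c_w}\max(1,\rho)^{-\ell}$. This is the first bound. The bounds for $Q$ are proved in the same way with $Y$ omitted.
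\end{proof}

We now construct two auxiliary forms. The first bounds the greatest common divisor of $A(x)$ and $B(y)$.

\begin{prop}\label{gcd}
For each $\ell\geq2$ there is a nonzero form $P_\ell(X,Y)$ of bidegree $(D,D)$ such that all periodic $x,y$ with $P_\ell(x,y)\neq0$ satisfy
$$\int\Bigl(\min(\alpha_w(x),\beta_w(y))-c_w\log\ell\Bigr)^+dw\leq\frac{C\log\ell}\ell.$$
\end{prop}

\begin{proof}
Let $r_i$ be the remainder of $b_i$ modulo $A^\ell$, and $r'_j$ that of $b'_j$ modulo $B^\ell$. We claim their coefficients are bounded by $e^{c_wD}$. Away from $S$ they are integral. Above $S$, write $A=A_0X_0^a(1+u)$, where $A_0$ is a constant and $u$ is a polynomial in the $X_j/X_0$ without constant term. The quotient of $b_i$ by $A^\ell$ is the polynomial part of $b_iA_0^{-\ell}X_0^{-a\ell}(1+u)^{-\ell}$. It involves only terms of $(1+u)^{-\ell}$ of degree at most $D$. Their coefficients are at most $2^\ell C^D$, by Cauchy's estimate on a fixed polydisk where $|u|_w\leq1/2$. The claim follows.

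The form $P_\ell=\sum\xi_{ij}b_ib'_j$ lies in $(A^\ell,B^\ell)$ as soon as $\sum\xi_{ij}r_i(X)r'_j(Y)=0$. This is a system of $R^2$ equations of height at most $CD$ in $M^2$ unknowns. By \eqref{codim}, $R^2D/M^2$ is bounded, so Lemma~\ref{siegel} gives a solution with $h(\xi)\leq C\log\ell$. Integrate the first inequality of Lemma~\ref{schwarz} and apply the product formula to $P_\ell(x,y)$.
\end{proof}

The second shows that few conjugates of $x$ are close to the critical divisor at the places of $S$.

\begin{prop}\label{tail}
There is a constant $C_1>0$ with the following property. For each $\ell\geq2$ there is a nonzero form $Q_\ell$ of degree at most $C\ell^2$ such that, for every periodic $x$ with $Q_\ell(x)\neq0$, the places $w$ above $S$ with $\alpha_w(x)\geq C_1\log\ell$ have measure at most $C/\ell$.
\end{prop}

\begin{proof}
We may treat one $v\in S$ at a time and multiply the resulting forms. Let $V\subset K^M$ consist of the $\xi$ for which $A^\ell$ divides $\sum\xi_ib_i$. In a system of $R$ equations for $V$, select a maximal minor of largest $v$-adic absolute value. By Cramer's rule, after reordering, $V$ is given by
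$$\xi_i=\sum_{j>R}u_{ij}\xi_j\quad(1\leq i\leq R),\qquad|u_{ij}|_v\leq1.$$
Put $T=\ell\log\ell$. Choose $u'_{ij}\in K$ with $|u_{ij}-u'_{ij}|_v\leq e^{-T}$, so that the vector formed by $1$ and all the $u'_{ij}$ has height at most $CT$. In a function field, Riemann--Roch allows this with poles of order $O(T)$ at one other place. At a place of a number field above a prime $q$, use algebraic integers reduced modulo $q^{O(T)}$. At an archimedean place, use a fixed lattice of $K_v$ contained in $K$, scaled by $2^{-O(T)}$.

By Lemma~\ref{siegel} and \eqref{codim}, the system with coefficients $u'_{ij}$ has a nonzero solution $\xi$ with $h(\xi)\leq C\log\ell$. Let $Q=\sum\xi_ib_i$. The vector $\xi'\in V$ with the same last $M-R$ coordinates satisfies $\|\xi'\|_v\leq M\|\xi\|_v$ and $\|\xi-\xi'\|_v\leq Me^{-T}\|\xi\|_v$. Apply Lemma~\ref{schwarz} to $\xi'$ and $\xi-\xi'$ separately. If $C_1$ is large, then at each $w$ above $v$ with $\alpha_w(x)\geq C_1\log\ell$ we get
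$$\log|Q(x)|_w\leq\log\|\xi\|_w+C\log\ell-\ell\log\ell.$$
At the other places use the general bound of Lemma~\ref{schwarz}. The product formula shows that the measure in question, multiplied by $\ell\log\ell$, is at most $C\log\ell$.
\end{proof}

The critical height enters through the equidistribution theorem of Yuan~\cite{Yua} for number fields, and of Faber~\cite{Fab} and Gubler~\cite{Gub} for function fields. We need this case of it: if a net of periodic points eventually leaves every hypersurface, then their Galois orbits equidistribute to $\mu_v$ at each place $v$. Write $\eta=\hc(f)>0$.

\begin{lem}\label{mass}
For all large $n$ there is a hypersurface of degree at most $Cn^6$, containing the critical divisor, outside which every periodic point $x$ satisfies
$$\int\bigl(\alpha_w(x)-n^21_S\bigr)^+dw\geq\eta/2.$$
\end{lem}

\begin{proof}
For $0\leq T\leq n^2$, the product formula for $A(x)$ shows that the integral equals
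\begin{equation}\label{split}
\int1_S\log\max(|A(x)|_w,e^{-T})\,dw-\int1_S\bigl(\min(\alpha_w(x),n^2)-T\bigr)^+dw.
\end{equation}
Take $T=C_1i_0\log2$, and choose $I$ with $n^3\leq2^I<2n^3$. Suppose $Q_{2^i}(x)\neq0$ for $i_0\leq i\leq I$. Integrating the distribution function of $\alpha_w(x)$, we see from Proposition~\ref{tail} that the second integral in \eqref{split} is at most
$$C\sum_{i\geq i_0}2^{-i}+Cn^22^{-I}.$$
Fix $i_0$, and hence $T$, so that this is at most $\eta/4$ for all large $n$.

The function $\max(\log|A|_v-a\Gamma_v,-T)$ is continuous. The weighted sum of its integrals against $\mu_v$ over $v\in S$ is at least $\eta$, because places outside $S$ contribute nothing to $\hc(f)$: there $\mu_v$ is the point mass at the Gauss point. By equidistribution, the periodic points at which the first integral in \eqref{split} is less than $3\eta/4$ are not Zariski dense. They lie on a hypersurface independent of $n$. Take its union with the zero loci of $A$ and of the $Q_{2^i}$.
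\end{proof}

The rest of the proof uses two geometric facts.

\begin{lem}\label{count}
\begin{enumerate}
\item A hypersurface of degree $e$ contains at most $Ce\,d^{(N-1)n}$ fixed points of $f^n$, and likewise for $g^n$.
\item Let $E$ be a nonzero form on $(\PP^N)^{s+1}$ of degree $e$ in each factor. If $0=j_0<\dots<j_s$ and $d^{j_{i+1}-j_i}>e$ for all $i$, then $E(Y,G^{j_1}Y,\dots,G^{j_s}Y)$ is not identically zero.
\end{enumerate}
\end{lem}

\begin{proof}
The fixed points form a finite set cut out by forms of degree $d^n+1$. So $N-1$ general combinations of these forms meet the hypersurface in a finite set, and B\'ezout's theorem gives the first claim.

The ring $\overline K[Y]$ is free over the subring generated by the components of $G^j$. The ideal generated by these components has no nonzero element of degree less than $d^j$, so the monomials of degree $e<d^j$ are part of a basis. Expand $E$ in the monomials of its first group of variables and apply this with $j=j_1$. The second claim follows by induction on $s$.
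\end{proof}

They imply that a point can be algebraically related to only a few stretches of a typical cycle.

\begin{prop}\label{arcs}
Let $P(X,Y)$ be a nonzero bihomogeneous form with both degrees at most $e$, where $e\geq2$. After excluding at most $Cn^Ne^{N+1}d^{\theta_0n}$ cycles of $f$ and $g$, the following holds for all $x$ and $y$ of exact period $n$ under $f$ and $g$. The set
$$J=\{j\in\mathbb Z/n\mathbb Z:P(x,g^jy)=0\}$$
is covered by $N$ arcs, each consisting of at most $C\log e$ consecutive residues.
\end{prop}

\begin{proof}
Let $U(X)$ be a nonzero coefficient of $P$ as a polynomial in $Y$, and exclude the cycles of $f$ that meet $U=0$. Consider the locus
$$P(x,y_0)=\dots=P(x,y_N)=0$$
in $(\PP^N)^{N+2}$. Its components not contained in $U=0$ have dimension at most $N+(N+1)(N-1)=N(N+1)-1$. By B\'ezout's theorem, their degrees in the Segre embedding sum to at most $Ce^{N+1}$. The same two bounds hold for their projections to the last $N+1$ factors. These projections therefore lie in the zero locus of a nonzero form $E(Y^{(0)},\dots,Y^{(N)})$ of degree $e'\leq Ce^{N+1}$ in each factor.

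Exclude the cycles of $g$ that contain a zero of one of the forms
$$E(Y,G^{j_1}Y,\dots,G^{j_N}Y),\quad 0=j_0<\dots<j_N\leq\frac{Nn}{N+1},\quad d^{j_{i+1}-j_i}>e'.$$
There are at most $n^N$ of these forms. They are nonzero by Lemma~\ref{count}, and have degree at most $Ce'd^{Nn/(N+1)}$. Since $N-1+N/(N+1)=\theta_0$, the same lemma bounds the number of excluded cycles as claimed.

Suppose $J$ contained $N+1$ residues at mutual distances greater than $\log_de'$. List them in cyclic order, starting just after the longest gap. They span at most $Nn/(N+1)$ steps, so the cycle of $y$ has been excluded. Thus a maximal subset of $J$ with such distances has at most $N$ elements, and arcs centered at them cover $J$.
\end{proof}

Let $m_n\geq d^{\theta n}$ be the number of matched pairs of period $n\in\mathcal N$. Call a collection of matched pairs \textbf{negligible} if it has $n^{O(1)}d^{\theta_0n}$ members of period $n$. Each cycle belongs to at most one matched pair, so excluding this many cycles removes a negligible collection. We can now prove the concentration described in the introduction.

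\begin{prop}\label{fixed}
There is a nonzero bihomogeneous form $P$, independent of $n$, such that for all matched pairs $(\OO,\OO')$ outside a negligible collection, and all $x\in\OO$, some $y\in\OO'$ satisfies $P(x,y)=0$.
\end{prop}

\begin{proof}
Let $n$ be large, and choose $I$ with $n^2\leq2^I<2n^2$. Exclude the cycles of $f$ meeting the hypersurface of Lemma~\ref{mass}, and the cycles excluded by Proposition~\ref{arcs} for the forms $P_{2^i}$ with $1\leq i\leq I$. This removes a negligible collection. Let $(\OO,\OO')$ be a remaining pair, and let $x\in\OO$.

The two multipliers are equal and nonzero. By \eqref{mult} and the bound $\log|A|_w\leq c_w$ on periodic lifts,
$$\alpha_w(x)\leq c_wn+\sum_{y\in\OO'}\beta_w(y).$$
Hence $\sum_y\min(\alpha_w(x),\beta_w(y))\geq\alpha_w(x)-c_wn$. For large $n$ it follows that
$$\sum_{y\in\OO'}\Bigl(\min(\alpha_w(x),\beta_w(y))-\tfrac n21_S\Bigr)^+\geq\bigl(\alpha_w(x)-n^21_S\bigr)^+.$$
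Let $\gamma(y)$ be the integral over $w$ of the term indexed by $y$. Lemma~\ref{mass} gives $\sum_y\gamma(y)\geq\eta/2$.

Fix $i_0\geq1$, and suppose that $P_{2^{i_0}}(x,y)\neq0$ for all $y\in\OO'$. Let $i(y)$ be the largest $i\in[i_0,I]$ with $P_{2^i}(x,y)\neq0$. Since $c_w\log2^I\leq\frac n21_S$ for large $n$, Proposition~\ref{gcd} gives $\gamma(y)\leq Ci(y)2^{-i(y)}$. If $i(y)=i<I$, then $P_{2^{i+1}}(x,y)=0$. By Proposition~\ref{arcs} there are at most $Ci$ such $y$. At most $n$ points have $i(y)=I$. Therefore
$$\frac\eta2\leq C\sum_{i\geq i_0}i^22^{-i}+\frac{C\log n}n,$$
with $C$ independent of $i_0$ and $n$. For a sufficiently large fixed $i_0$ this fails for all large $n$. Take $P=P_{2^{i_0}}$.
\end{proof}

The last step is a recurrence argument in the Zariski topology, in the spirit of~\cite{BGT}. Let $\Sigma_n$ be the union of the products $\OO\times\OO'$ over the matched pairs of period $n$. Both $f\times\mathrm{id}$ and $\mathrm{id}\times g$ permute it. For a closed set $Z\subset\PP^N\times\PP^N$, put
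$$\delta(Z)=\limsup_{n\in\mathcal N}\frac{\#(Z\cap\Sigma_n)}{nm_n}.$$
Since $\theta>\theta_0$, removing a negligible collection does not change $\delta$. By Proposition~\ref{fixed}, the hypersurface $P=0$ has $\delta\geq1$.

Let $W$ be a minimal closed subset of this hypersurface with $\delta(W)>0$. It is irreducible because $\delta$ is subadditive, and by minimality $W\cap\bigcup\Sigma_n$ is dense in it. It surjects onto both factors, since otherwise Lemma~\ref{count} would give $\#(W\cap\Sigma_n)=O(nd^{(N-1)n})$.

\begin{lem}\label{periodic}
The variety $W$ is periodic under $f\times g$.
\end{lem}

\begin{proof}
Fix an integer $L$ with $L\delta(W)>N+1$. For a matched pair $(\OO,\OO')$ and $x\in\OO$, let
$$\mathcal E(x)=\{(i,y):0\leq i<L,\ y\in\OO',\ (f^ix,y)\in W\}.$$
Apply Proposition~\ref{arcs} to $\prod_{i<L}P(F^iX,Y)$ and remove the resulting negligible collection. The points $y$ occurring in $\mathcal E(x)$ then lie in $N$ arcs of $\OO'$ whose length is bounded independently of $n$. In particular $\#\mathcal E(x)$ is bounded.

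There are at most $nm_n$ points $x$, whereas
$$\sum_x\#\mathcal E(x)=L\,\#(W\cap\Sigma_n)\geq(N+1)nm_n$$
for infinitely many $n$. For these $n$, the number of $x$ with $\#\mathcal E(x)>N$ is at least a fixed positive multiple of $nm_n$. For each such $x$, two distinct elements $(i,y)$ and $(i+s,g^ty)$ of $\mathcal E(x)$ use the same arc. Here $0\leq s<L$, the integer $t$ is bounded, $(s,t)\neq(0,0)$, and negative powers of $g$ are taken within $\OO'$. Only finitely many triples $(i,s,t)$ can occur. So one of them occurs for at least a fixed positive multiple of $nm_n$ points $x$, for infinitely many $n$.

For this triple put $\phi=f^s\times g^{t^+}$ and $\psi=\mathrm{id}\times g^{(-t)^+}$. Each of the points $(f^ix,y)$ just found lies in $W\cap\phi^{-1}(\psi(W))$. This closed set thus has $\delta>0$, and so equals $W$. As $\phi$ and $\psi$ are finite, we conclude that $\phi(W)=\psi(W)$.

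It remains to see that $s=t$. Write $\dim W=N+e$ with $0\leq e<N$, let $H_1,H_2$ be the hyperplane classes of the two factors, and consider the ratio
$$\frac{H_1^NH_2^e\cdot W}{H_1^eH_2^N\cdot W}.$$
Its numerator and denominator are positive because $W$ surjects onto both factors. By the projection formula, replacing $W$ with $(f^i\times g^j)(W)$ multiplies the ratio by $d^{(i-j)(N-e)}$. Hence $s-t^+=-(-t)^+$. So $s=t>0$, and $(f\times g)^s(W)=W$.
\end{proof}

Let $r$ be the exact period of $W$. Every point of $W\cap\Sigma_n$ also lies in $(f\times g)^n(W)$. If $r$ does not divide $n$, these points lie in the proper closed subset $\bigcup_{0<j<r}W\cap(f\times g)^j(W)$, which has $\delta=0$. Therefore $r$ divides infinitely many elements of $\mathcal N$. This completes the proof of Theorem~\ref{main}.

\section{Rational Functions in Positive Characteristic}\label{line}

In characteristic $p$, periodic points can have very high multiplicity. To apply Theorem~\ref{main}, we show that a wandering critical point forces many of them to be simple.

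\begin{lem}\label{simple}
Let $K$ be the function field of a curve over an algebraically closed field $k_0$. Suppose that $f\in K(z)$ has a critical point $c\in\PP^1(K)$ with $\hat h_f(c)>0$. Let $Z_n$ be the set of fixed points of $f^n$ whose multiplier is not in $k_0^*$. Then $\#Z_n\geq d^n/C$ for all large $n$.
\end{lem}

\begin{proof}
Let $\Delta_w$ be the chordal metric. For $x\neq y$ we have $\int-\log\Delta_w(x,y)\,dw=h(x)+h(y)$. Hence
\begin{equation}\label{total}
\sum_v-\log\Delta_v(f^nc,c)\geq d^n\hat h_f(c)-C.
\end{equation}

Each fixed place $v$ contributes only $O(n)$ to this sum. This is a version of a lemma of Przytycki~\cite{Prz}. Indeed, since $f$ is Lipschitz and $c$ is critical, there is a $\Lambda\geq1$ with $\Delta_v(f^nz,f^nc)\leq\Lambda^n\Delta_v(z,c)^2$ for all $z$ and $n\geq1$. Let $\epsilon_n=\Delta_v(f^nc,c)>0$. If $\epsilon_n<\Lambda^{-n}$, then $f^n$ maps the set $\Delta_v(z,c)=\epsilon_n$ into itself, so $\epsilon_{jn}=\epsilon_n$ for all $j\geq1$. Any two such indices $n,n'$ therefore have $\epsilon_n=\epsilon_{nn'}=\epsilon_{n'}$, and so there are only finitely many of them.

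Now let $v$ be a place of good reduction with $\epsilon_n<1$. In an integral coordinate with $c=0$, the map $f^n$ is a series $u_0+u_2z^2+\cdots$ with integral coefficients and $|u_0|_v=\epsilon_n$. By Hensel's lemma it has a fixed point $x$ with $\Delta_v(x,c)=\epsilon_n$. Its multiplier has absolute value less than $1$, so $x\in Z_n$. Discarding the finitely many places of bad reduction from \eqref{total}, we obtain
$$d^n\hat h_f(c)-Cn\leq\sum_{x\in Z_n}\int-\log\Delta_w(x,c)\,dw=\sum_{x\in Z_n}\bigl(h(x)+h(c)\bigr)\leq C\,\#Z_n,$$
because periodic points have bounded height.
\end{proof}

\begin{lem}\label{genus}
Let $f\in k(z)$ be separable, of degree $d\geq2$, and not PCF. Let $u$ be a self-map of a smooth projective curve $Z$, and let $\pi:Z\to\PP^1$ be a separable nonconstant map with $\pi\circ u=f\circ\pi$. Then $Z\cong\PP^1$.
\end{lem}

\begin{proof}
The map $u$ is separable of degree $d$, so $Z$ has genus at most $1$. If the genus is $1$, then $u$ is unramified. Whenever $f\circ\pi$ is ramified at $z$, the map $\pi$ is then ramified at $u(z)$. So the finite set of branch values of $\pi$ contains the critical values of $f$ and is mapped into itself by $f$. This would make $f$ PCF.
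\end{proof}

\begin{proof}[Proof of Theorem~\ref{charp}]
Let $c$ be a critical point of $f$ with infinite orbit. Then $f$ is not conjugate to a map over $\Fp$, so some coordinate $t$ of its class in the affine moduli space $\mathrm M_d$ is transcendental. Extend $t$ to a transcendence basis $t,t_2,\dots,t_s$ of the field generated over $\Fp$ by the coefficients of $f$ and $g$. Let $k_0$ be the algebraic closure of $\Fp(t_2,\dots,t_s)$, and let $K$ be a finite extension of $k_0(t)$ over which $f,g,c$ are defined. Then $f$ is not isotrivial over $k_0$. Baker~\cite{Bak2} proved that, for a non-isotrivial map over a function field, only preperiodic points have canonical height zero. So $\hc(f)\geq\hat h_f(c)>0$.

At most $2d-2$ cycles of $f$ have multiplier $0$. Hence $g$ has a nonzero multiplier, and is separable. Let $n$ be a large prime at which the spectra agree. A fixed point whose multiplier is not $1$ is simple, so each $\lambda\notin k_0$ is the multiplier of equally many distinct fixed points of $f^n$ and of $g^n$. On each side, all but at most $d+1$ of the fixed points have exact period $n$. By Lemma~\ref{simple}, $f$ and $g$ share at least $d^{2n/3}$ multipliers of period $n$, none of them in $k_0$.

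Here $\theta_0=1/2$, so Theorem~\ref{main} applies, and $r=1$ because $r$ divides infinitely many primes. Let $Z$ be the normalization of the invariant curve $W$, with projections $\pi_1,\pi_2$ and induced self-map $h$. Let $q_i$ be the inseparable degree of $\pi_i$. One of $q_1,q_2$ equals $1$, since $\pi_1$ and $\pi_2$ generate the function field of $Z$.

Choose a smooth point of $W$ that comes from a matched pair, of period $n$ say, and at which each $\pi_i$ has local degree $q_i$. It is a fixed point of $h^n$; let $\lambda$ be its multiplier. Comparing leading terms in local coordinates shows that the two matched multipliers are $\lambda^{q_1}$ and $\lambda^{q_2}$. They are equal and not in $k_0$, so $q_1=q_2=1$. Finally $Z\cong\PP^1$ by Lemma~\ref{genus}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{finite}]
The isospectral pairs form a closed subset of $\operatorname{Rat}_d\times\operatorname{Rat}_d$, defined over $\Fp$, where $\operatorname{Rat}_d$ is the variety of rational functions of degree $d$. Let $V$ be an irreducible closed subvariety of it over $\Fp$. We show by induction on $\dim V$ that the pairs in $V$ that are not intertwined lie in finitely many fibers, all defined over $\Fp$. This is clear if the spectra are constant on $V$.

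Otherwise, at the generic point $(f,g)$ of $V$, some multiplier $\lambda$ of $f$ is transcendental over $\Fp$. Choose an absolute value with $0<|\lambda|<1$. By~\cite[Theorem 1.5]{BIJL}, in residue characteristic $p>d$ a cycle with such a multiplier attracts a critical point with infinite orbit. So $f$ is not PCF, and it is separable since $p>d$. Theorem~\ref{charp} provides $h,\pi_1,\pi_2$. The pairs admitting such maps, of the same degrees, form a constructible set containing the generic point of $V$. This set contains a dense open subset of $V$, and we apply the inductive hypothesis to the components of the complement.
\end{proof}

The last argument follows Pakovich's analysis of complex semiconjugacies~\cite{Pak}. We give it in a form that allows wild ramification.

\begin{proof}[Proof of Corollary~\ref{chain}]
Start with $f\circ\pi=\pi\circ h$, where $\pi=\pi_1$. By L\"uroth's theorem, $k(\pi,h)=k(U)$ for some $U\in k(z)$. Write $\pi=\pi'\circ U$ and $h=V\circ U$. Then $f\circ\pi'=\pi'\circ(U\circ V)$. If $\deg U>1$, this elementary transformation of $h$ lowers the degree of $\pi$. After finitely many steps we reach $f\circ\pi=\pi\circ h_1$, with $\pi$ separable and $k(\pi,h_1)=k(z)$.

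Let $E=k(z)$ and $E_0=k(\pi)$, and let $\widehat E$ be the Galois closure of $E/E_0$. Extend the substitution $z\mapsto h_1(z)$ to an embedding $\sigma$ of $\overline E$ into itself. We have $\sigma E_0\subset E_0$ and $E=E_0\cdot\sigma E$. The field $E_0\cdot\sigma\widehat E$ is Galois over $E_0$, contains $E$, and has degree at most $[\widehat E:E_0]$ over $E_0$. It therefore equals $\widehat E$, so $\sigma\widehat E\subset\widehat E$.

Thus $\sigma$ defines a self-map $u_1$ of the curve with function field $\widehat E$, lifting both $h_1$ and $f$. By Lemma~\ref{genus} this curve is $\PP^1$. The maps $f$ and $h_1$ are the quotients of $u_1$ by the Galois groups of $\widehat E/E_0$ and $\widehat E/E$. The same argument, applied to $g\circ\pi_2=\pi_2\circ h$, gives $h_2$ and $u_2$. Both $h_1$ and $h_2$ are joined to $h$ by elementary transformations.
\end{proof}

\end{document}
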